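\documentclass[11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{keythm}{Theorem \ref{Thm:summit}}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\scl}{scl}
\newcommand{\R}{\mathbf{R}}

\title{Genus bounds for chains in right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that every non-trivial integral chain in a free group has stable commutator length at least $1/2$. The same holds in a right-angled Artin group exactly when the defining graph has no induced path on four vertices. For an arbitrary defining graph we prove the lower bound $1/(\Delta+50)$, where $\Delta$ is the length of a longest induced path in the complement graph. By examples of Chen and Heuer, no bound larger than $1/\Delta$ is possible. We also obtain the bound $1/(2k+49)$ for graphs of chromatic number $k$, and $1/16$ for triangle-free graphs.
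\end{abstract}

\section{Introduction}

A finite collection of loops in a space with fundamental group $G$ is recorded by an \emph{integral chain} $c=\sum n_ig_i$. Its \emph{stable commutator length} $\scl(c)$ is the infimum of $-\chi(S)/2n$ over surfaces $S$ whose boundary wraps $n$ times around the collection (see \cite{Cal} and Section~\ref{Sec:prelim}). Call $c$ \emph{trivial} if it reduces to zero using homogeneity, conjugation, and the rule $gh=g+h$ for commuting elements. Trivial chains have $\scl$ equal to zero. We ask how small $\scl$ can be on the other chains.

For a single element $g\ne1$ of a free group, Culler \cite{Cul} proved $\scl(g)\ge1/6$, and Duncan and Howie \cite{DH} proved the optimal bound $1/2$. In a right-angled Artin group $A(\Gamma)$, Forester, Soroko and Tao \cite{FST} obtained $1/(6k)$ when $\Gamma$ has chromatic number $k$, and $1/20$ when $\Gamma$ is triangle-free. The bound $1/24$ for all $\Gamma$ is due to Fern\'os, Forester and Tao \cite{FFT}. Heuer \cite{Heuer} proved the optimal bound $1/2$, which settles the case of one element.

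Less is known for chains. In free groups the best bound we know of is Tao's $1/8$ \cite{Tao}; see also \cite{CH2}. Let $\Delta=\Delta(\Gamma)$ be the number of edges in a longest induced path of the complement of $\Gamma$. Chen and Heuer \cite[Theorem A]{CH} showed that the optimal gap for integral chains in $A(\Gamma)$ lies between $1/(12\Delta+24)$ and $1/\Delta$. We improve both lower bounds.

\begin{theorem}\label{Thm:1}
Suppose that $\Gamma$ has no induced path on four vertices; for instance, $A(\Gamma)$ may be free. Then every non-trivial integral chain $c$ in $A(\Gamma)$ satisfies
\[ \scl(c)\ \ge\ \frac12 . \]
\end{theorem}

\begin{theorem}\label{Thm:2}
Let $\Gamma$ be any finite graph, and let $d$ be the size of its largest complete subgraph. Then every non-trivial integral chain $c$ in $A(\Gamma)$ satisfies
\[ \scl(c)\ \ge\ \frac1{\Delta+50}\qquad\text{and}\qquad \scl(c)\ \ge\ \frac1{4d+8}. \]
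\end{theorem}

The constant in Theorem~\ref{Thm:1} is optimal, since $\scl([a,b])=1/2$ in $\langle a,b\rangle$. So is the hypothesis. The path on four vertices is its own complement, so if $\Gamma$ contains it then $\Delta\ge3$, and \cite{CH} provides a chain with $0<\scl(c)\le1/3$. As a genus bound, the theorem says that if $x_1^n\cdots x_m^n$ is a product of $h$ commutators, with $n\geq 1$, and $x_1+\dots+x_m$ is non-trivial, then $n\le 2h+m-2$.

Since $\Delta\le2d-1$ and $d\le k$, Theorem~\ref{Thm:2} gives $\scl(c)\ge1/(2k+49)$ for chromatic number $k$, and $\scl(c)\ge1/16$ for triangle-free graphs. For chains the dependence on $k$ is real and the coefficient $2$ is optimal: the complement of a path on $2k$ vertices has chromatic number $k$ and $\Delta=2k-1$.

It is natural to expect the optimal gap in a non-abelian $A(\Gamma)$ to be exactly $1/\max(2,\Delta)$. We prove this for $\Delta\le2$. For $\Delta\ge3$ we do not: we show only that the reciprocal of the gap lies between $\Delta$ and $\Delta+50$.

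\subsection*{Methods}

Theorem~\ref{Thm:1} comes from a result on free products of orderable groups (Theorem~\ref{Thm:free}). We assign heights to the boundary points of a surface and estimate $\chi$ by following a segment from a lowest point to a highest one. This way of counting goes back to Duncan and Howie \cite{DH}, and underlies the stackings of Louder and Wilton \cite{LW} and the work of Helfer and Wise \cite{HW}. With several words, the difficulty is to make the lowest and highest points lie on the same word. We allow heights to jump upward, and deform an action on the line until a single segment realizes the greatest climb. This is the \emph{unique summit property}, proved in Section~\ref{Sec:summit}.

Theorem~\ref{Thm:2} uses counting quasimorphisms in the style of Brooks \cite{Br}. As in \cite{Tao,CH}, we count patterns taken from a word of maximal period. A local form of the non-overlapping property of \cite{FST} shows that essentially only one side of a tripod contributes to the defect. A further factor of two comes from passing to a minimal set of generators that detects the chain.

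\section{Preliminaries}\label{Sec:prelim}

\begin{definition}[Stable commutator length]
Two integral chains in $G$ are \emph{equivalent} if they are related by the moves $g^n\leftrightarrow ng$, $hgh^{-1}\leftrightarrow g$, and $gh\leftrightarrow g+h$ for commuting $g,h$. A chain is \emph{trivial} if it is equivalent to $0$.

Write $c=\sum n_ig_i$ with $n_i>0$, and represent $g_i$ by a loop $\gamma_i$ in a space $X$ with fundamental group $G$. An \emph{admissible surface} of degree $n\ge1$ is a map to $X$ from a compact oriented surface $S$ such that each boundary component covers some $\gamma_i$ with positive degree, the total degree over $\gamma_i$ being $nn_i$. Then
\[ \scl(c)\ =\ \inf_S\frac{-\chi^-(S)}{2n}, \]
where $\chi^-$ ignores spheres and disks \cite[Proposition 2.13]{Cal}. If there is no such surface, $\scl(c)=\infty$.
\end{definition}

Equivalent chains have the same $\scl$, and homomorphisms do not increase $\scl$ \cite[Section 2.1]{CH}. Suppose $h\colon G\to\R$ satisfies $|h(gg')-h(g)-h(g')|\le D$ for all $g,g'$, where $D>0$. Put $\bar h(g)=\lim h(g^n)/n$ and extend $\bar h$ linearly to chains. Bavard duality \cite[Lemma 2.58, Theorem 2.79]{Cal} gives
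\begin{equation}\label{Eq:bavard}
\scl(c)\ \ge\ \frac{\bar h(c)}{4D}.
\end{equation}

\begin{definition}[Right-angled Artin group]
The group $A(\Gamma)$ is generated by the vertex set $V$ of a finite simplicial graph $\Gamma$, with two generators commuting when they span an edge. Let $\Lambda$ be the complement of $\Gamma$. From now on the words \emph{adjacent}, \emph{edge} and \emph{connected}, applied to generators, refer to $\Lambda$ and its induced subgraphs.
\end{definition}

We use the following standard facts; see \cite{Ser} and \cite[Section 6]{FST}. Reduced words for the same element differ by commutations. Thus the letters of a reduced word carry a well-defined partial order, generated by declaring that a letter precedes each later letter whose generator is equal or adjacent to its own. Since the Cayley graph is median, three elements with product $1$ have reduced words
\[ y_1^{-1}y_2,\qquad y_2^{-1}y_3,\qquad y_3^{-1}y_1 . \]
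We call these the \emph{sides} of a \emph{tripod}. The point between the two factors of a side is its \emph{break}.

Call a cyclically reduced word \emph{basic} if its support is connected and it is not a proper power in $A(\Gamma)$. Every element is conjugate to a product of powers of commuting basic words. Hence every non-trivial integral chain is equivalent to one in \emph{standard form}
\[ c=\sum_{u\in W}n_uu , \]
where $W$ is a finite non-empty set of basic words, no two are conjugate up to inversion, and the $n_u$ are non-zero integers.

\begin{definition}[Right order]
A \emph{right order} on $G$ is a total order such that $v<v'$ implies $vz<v'z$. The reverse of a right order is a right order.
\end{definition}

Right-angled Artin groups are right-orderable \cite{DT}, as are free products of right-orderable groups \cite{DNR}. All actions on $\R$ below are right actions by increasing homeomorphisms. Given a right order on a countable group $G$, there are an action on $\R$ and a point $\beta$ such that $v\mapsto\beta\cdot v$ is strictly increasing \cite{DNR}.

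Conversely, let a right-orderable group act on $\R$, and fix $\beta\in\R$. Comparing first the \emph{heights} $\beta\cdot v$, and breaking ties by any right order, gives a right order that we call a \emph{refinement} of the action. Two given distinct elements of equal height can be put in either order by a suitable refinement.

\section{Surfaces with heights}

In this section and in Section~\ref{Sec:summit}, $G=A*B$, where $A$ and $B$ are countable and right-orderable. Also $W$ is a finite non-empty set of cyclic words of even positive length whose letters lie alternately in $A-\{1\}$ and $B-\{1\}$. We assume that no word of $W$ is a proper power, and that no two agree up to rotation and inversion.

\subsection*{Cuttings}

\begin{definition}[Cutting]
A \emph{cutting} of $W$ consists of a right order on $G$, a reading direction for each word of $W$, and a subdivision of each directed cyclic word into non-empty subwords, called \emph{pieces}, such that:
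\begin{enumerate}
\item every piece is $<1$;
\item every non-empty proper prefix of a piece is $>1$;
\item some piece has at least two letters.
\end{enumerate}
The \emph{summit} is the largest element of $G$ that is a proper prefix of a piece. The \emph{multiplicity} is the number of pieces that begin with the summit. Pieces at different places in $W$ are counted separately, even if they spell the same word.
\end{definition}

The following is proved in Section~\ref{Sec:summit}.

\begin{keythm}
The set $W$ has a cutting of multiplicity one.
\end{keythm}

\subsection*{Counting arcs}

\begin{theorem}\label{Thm:free}
There is a word $w\in W$ such that, for all integers $n_u$ and all integral chains $c_A$ in $A$ and $c_B$ in $B$,
\[ \scl\Big(\sum_{u\in W}n_uu+c_A+c_B\Big)\ \ge\ \frac{|n_w|}2 . \]
\end{theorem}

\begin{proof}
Take a cutting of multiplicity one, with summit $g$. Let $e_0$ be the piece beginning with $g$, and let $w$ be the word containing it.

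A \emph{position} is a gap between consecutive letters of a word of $W$. It belongs to the piece $e$ containing the next letter. We give it the value $\eta=(p,e)$, where $p$ is the prefix of $e$ preceding it. Order the set of pieces so that $e_0$ is least, and order $G\times\{\text{pieces}\}$ lexicographically. The group $G$ acts on the first coordinate, preserving the order. The function $\eta$ is injective. If the letter $x$ leads from position $z$ to position $z'$, in the direction of the cutting, then
\begin{equation}\label{Eq:step}
\eta(z)x\ \le\ \eta(z').
\end{equation}
Equality holds unless $x$ is the last letter of a piece; in the case of equality we call the letter \emph{flat}. The minimum of $\eta$ is at the start $z_0$ of $e_0$, and the maximum is at the end $z_1$ of its prefix $g$. All letters between $z_0$ and $z_1$ are flat.

Form $X$ by joining spaces with fundamental groups $A$ and $B$ by an edge, and use the midpoint $*$ of this edge as base point. Represent each $u\in W$ by a loop that crosses $*$ once at each position and nowhere else. Represent the terms of $c_A$ and $c_B$, which we may take to be non-trivial elements, by loops missing $*$.

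Let $S$ be admissible of degree $n$. We may discard its closed components. It has no disk components, since $G$ is torsion-free. Make the map transverse to $*$. The preimage of $*$ consists of circles, which we ignore, and arcs, whose endpoints are the points of $\partial S$ lying over positions. Cutting along the arcs gives
\[ -\chi(S)\ \ge\ \#\text{arcs}-\#\text{disks}, \]
where the disks are those components of the cut surface that are disks.

The oriented boundary of $S$ crosses an arc in opposite directions at its two ends. All boundary components over a given word run along it in the same direction. So the two ends of an arc lie over different positions. \emph{Mark} the end with the larger value of $\eta$. The number of marked points is the number of arcs. Points over $z_0$ are unmarked, and points over $z_1$ are marked.

The boundary of a disk $D$ consists alternately of arcs and letters. For each corner $z$ of $D$, let $\gamma(z)\in G$ be represented by a path in $D$ from $z$ to a fixed corner, and put $\eta_D(z)=\eta(z)\gamma(z)$. The two ends of an arc have the same $\gamma$, so a corner maximizing $\eta_D$ is marked. A letter $x$ from $z$ to $z'$ has $\gamma(z)=x\gamma(z')$. By \eqref{Eq:step}, $\eta_D(z)\le\eta_D(z')$, with equality if the letter is flat.

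We may therefore choose a letter of $\partial D$ whose terminal point maximizes $\eta_D$, and assign this marked point to $D$. Different disks receive different points, because the letter ending at a point lies in only one disk. If the chosen letter is flat, then its initial point also maximizes $\eta_D$, and is marked.

The segment from $z_0$ to $z_1$ has $n|n_w|$ disjoint lifts to $\partial S$. Each starts at an unmarked point and ends at a marked one. So each contains a flat letter going from an unmarked point to a marked point, and this marked point is assigned to no disk. Hence $-\chi(S)\ge n|n_w|$.
\end{proof}

\begin{remark}
One cannot take $w$ to be the longest word. In $\langle a,b\rangle$ we have $(abaab)^2=(aba)^2(baab)$. Hence the chain $2\,abaab-2\,aba-baab$ has $\scl$ at most $1/2$, although its longest word has coefficient $2$.
\end{remark}

\section{Proof of Theorem~\ref{Thm:1}}

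Let $c$ be in standard form. We induct on $\#V$. If $\#V=1$, then $c$ is not null-homologous and $\scl(c)=\infty$. Otherwise, by a theorem of Seinsche \cite{Sei}, the absence of an induced path on four vertices implies that $\Gamma$ or its complement is disconnected. So $A(\Gamma)$ is the free or direct product of two smaller groups $A(\Gamma_1)$ and $A(\Gamma_2)$ that satisfy the same hypothesis.

Suppose every word of $c$ lies in one of the two factors. This is automatic for a direct product, since basic words have connected support. Retract onto a factor containing at least one of the words. The image of $c$ is in standard form, and we are done by induction.

Otherwise the product is free, and the words of $c$ that involve both factors form a set to which Theorem~\ref{Thm:free} applies. All their coefficients are non-zero integers, so $\scl(c)\ge1/2$. \qed

\section{Proof of Theorem~\ref{Thm:2}}

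Let $c=\sum_{u\in W}n_uu$ be in standard form. Put $W^\pm=W\cup W^{-1}$ and $n_{u^{-1}}=-n_u$. Write $u^\infty$ for the bi-infinite reduced word $\cdots uuu\cdots$.

\subsection*{Diagrams}

For $x\in V$, the \emph{$x$-letters} of a reduced word are its occurrences of $x^{\pm1}$. The \emph{turn} between two consecutive $x$-letters is the element spelled by the letters lying strictly between them in the partial order. These letters form a reduced word. The \emph{$x$-word} is the sequence of $x$-letters, with their signs, alternating with the turns. Its periods are measured in $x$-letters.

\begin{lemma}\label{Lem:overlap}
Suppose the $x$-word of $u^\infty$ has period $p$. If a segment with $l$ $x$-letters and its inverse both occur in it, then $l\le p/2$.
\end{lemma}

\begin{proof}
Number the $x$-letters consecutively. The segment is matched to its inverse by a reflection $i\mapsto C-i$. The integers $2i$, for $i$ in the segment, and $2i+1$, for $i$ and $i+1$ in the segment, form an interval of $2l-1$ integers. If $l>p/2$, one of them is congruent to $C$ modulo $p$. If $2i\equiv C$, a letter equals its own inverse, which is absurd. If $2i+1\equiv C$, two consecutive $x$-letters have opposite signs and the turn between them is its own inverse. The turn is then trivial, so the two letters cancel. This is impossible in a reduced word.
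\end{proof}

Let $U\subset V$ be connected. The \emph{$U$-diagram} of a reduced word whose support contains $U$ consists of its $x$-words for $x\in U$, together with the linear order on the $x$- and $y$-letters for each edge $xy$ in $U$. A \emph{periodic diagram} is the diagram of some $u^\infty$.

For an edge $xy$, number the $x$-letters and the $y$-letters consecutively. Let $F_{xy}(i)$ be the number of the last $y$-letter before the $i$th $x$-letter. This function determines the order on the edge. Every $y$-letter between two consecutive $x$-letters belongs to their turn, so:
\begin{equation}\label{Eq:F}
\text{the increments $F_{xy}(i+1)-F_{xy}(i)$ are determined by the $x$-word.}
\end{equation}
In particular, a periodic $x$-word determines the density of $y$-letters relative to $x$-letters. An automorphism of a periodic diagram shifts the $x$-letters by an amount proportional to their density. So the automorphism group is infinite cyclic. By the \emph{period} of the diagram we mean its forward generator.

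For a periodic $U$-diagram $\tau$ and $u\in W^\pm$, let $\nu_u(\tau)$ be the number of periods of $\tau$ in one copy of $u$ if the $U$-diagram of $u^\infty$ is isomorphic to $\tau$. Otherwise let $\nu_u(\tau)=0$. Equivalently, for any letter $o$ of $\tau$, the number $\nu_u(\tau)$ counts the letters of $u$ at which the pointed $U$-diagram of $u^\infty$ is isomorphic to $(\tau,o)$. Define
\[ \mu_U(\tau)\ =\ \sum_{u\in W^\pm}n_u\,\nu_u(\tau). \]

\begin{lemma}
There is a connected set $U$ such that $\mu_U$ is not identically zero.
\end{lemma}

\begin{proof}
Let $w\in W$ have maximal support $U$, and let $\tau$ be the $U$-diagram of $w^\infty$, with period $T$. If $\nu_u(\tau)\ne0$ then $u$ has support exactly $U$, so $\tau$ determines the labeled partial order of $u^\infty$. Let $I$ be the set of letters to the left of some point of $u^\infty$. Then $TI-I$ spells an element $z$, and $u$ is conjugate to $z^{\nu_u(\tau)}$. Changing $I$ by finitely many letters conjugates $z$, so its conjugacy class depends only on $\tau$. Since basic words are not proper powers, $\nu_u(\tau)=1$ and $u$ is conjugate to $w$. Lemma~\ref{Lem:overlap} excludes $u=w^{-1}$. Thus $\mu_U(\tau)=n_w\ne0$.
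\end{proof}

\emph{For the rest of this section, $U$ is a smallest connected set with $\mu_U\not\equiv0$.}

\subsection*{Patterns}

\begin{definition}[Pattern]
A \emph{pattern} in a periodic $U$-diagram is a choice of a finite run of consecutive $x$-letters for each $x\in U$. We require that, for each edge $xy$ in $U$, some letter of one of the two runs lie between two letters of the other. An \emph{occurrence} of the pattern in a reduced word, or in a diagram, is a map of letters that sends each run to a run with the same generator, signs and turns, and preserves the order on each edge.
\end{definition}

If an $x$-letter of the pattern lies between two letters of the $y$-run, then an occurrence respects $F_{xy}$ at that letter. By \eqref{Eq:F} it does so along the whole $x$-run.

\begin{lemma}\label{Lem:recognize}
Let $a\in U$, and let $\tau,\tau'$ be periodic $U$-diagrams, each with at most $L$ $a$-letters per period. Let $f_x$ be the density of $x$-letters relative to $a$-letters in $\tau$. If a pattern in $\tau$ has at least $2Lf_x$ letters in its $x$-run for every $x$, then each of its occurrences in $\tau'$ extends to an isomorphism $\tau\to\tau'$.
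\end{lemma}

\begin{proof}
By the theorem of Fine and Wilf \cite{FW}, two sequences with periods $p,p'$ that agree on $p+p'-1$ consecutive terms are equal. Apply this to the pairs (sign, following turn). If $x$ has density $f_x$ in $\tau'$, then both $x$-words have a period at most $Lf_x$, so they agree. Then every neighbor $y\in U$ of $x$ has density $f_y$ in $\tau'$. Starting from $a$, we find that all the $x$-words agree. The orders on the edges then agree by \eqref{Eq:F}.
\end{proof}

We shall use functions $h(g)=C(g)-C(g^{-1})$, where $C$ counts occurrences of certain patterns. An occurrence in a side of a tripod \emph{straddles} if it uses letters both before and after the break. Occurrences that do not straddle cancel in the sum of $h$ over the three sides. The inverses of the three sides also form a tripod. So if, in every tripod, the straddling occurrences contribute a total of at most $D$ to $C$, then \eqref{Eq:bavard} holds with this $D$.

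Fix a periodic $x$-word of some $u^\infty$, with period $p$. Call a side of a tripod \emph{wide} if the $\lfloor p/2\rfloor+1$ $x$-letters just before the break form a segment of this word, and so do the $\lfloor p/2\rfloor+1$ $x$-letters just after it. Any two sides share some $y_i$ and read it in opposite directions. So Lemma~\ref{Lem:overlap} shows:
\begin{equation}\label{Eq:wide}
\text{at most one side of a tripod is wide.}
\end{equation}

\subsection*{The main estimate}

Let $U'\subset U$ be connected and let $a\in U'$. Let $\rho\ge0$ be an integer such that every vertex of $U$ is equal or adjacent to a vertex of $U'$ at distance at most $\rho$ from $a$ in $U'$. Among the diagrams with $\mu_U\ne0$, choose $\tau_0$ with the most $a$-letters per period. Let $\sigma$ be its restriction to $U'$. Say that $\sigma$ has $p$ $a$-letters per period, and that $\tau_0$ has $Pp$.

Let $\Omega$ be the set of isomorphism classes of pairs $(\tau,o)$, where $\tau$ restricts to $\sigma$, $\mu_U(\tau)>0$, and $o$ is an $a$-letter. Put $M=\sum_{(\tau,o)\in\Omega}\mu_U(\tau)$.

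\begin{proposition}\label{Prop:main}
We have $\displaystyle\scl(c)\ \ge\ \frac{M}{4(\rho+2P+1)\,p}$.
\end{proposition}

\begin{proof}
Put $N=\rho+2P$. For $(\tau,o)\in\Omega$, let $o'$ be the $a$-letter $Np$ steps after $o$. Let $\Pi(\tau,o)$ consist of all letters $z$ with $o\le z\le o'$ in the partial order generated by the orders in $\tau$.

For $x\in U$ put $p_x=f_xp$. By \eqref{Eq:F} this is an integer depending only on $\sigma$. If $x\in U'$ and the $x$-run has at least $jp_x+1$ letters, with $j\geq 1$, then the run of each neighbor $y\in U$ has at least $jp_y\ge(j-1)p_y+1$ letters. It follows that a vertex $x$ of $U'$ at distance $j\le\rho$ from $a$ has a run of at least $(N-j)p_x+1$ letters. Hence every $x\in U$ has a run of at least $2Pp_x$ letters. Each run therefore spans a full period of $\tau$, and encloses a letter of each neighboring run. So $\Pi(\tau,o)$ is a pattern. Every occurrence of it lies between the images of $o$ and $o'$.

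Let $C(g)$ be the number of $a$-letters of $g$ at which an occurrence of at least one of these patterns begins. Then $\bar h(c)$ is the sum of $\mu_U(\tau')$ over the pointed diagrams $(\tau',o)$ at whose base point some pattern begins. Only diagrams with $\mu_U(\tau')\ne0$ contribute, and these have at most $Pp$ $a$-letters per period. Lemma~\ref{Lem:recognize} gives $\bar h(c)=M$.

An occurrence straddles exactly when its first $a$-letter is before the break and its last is after. So each side of a tripod contributes at most $Np$. If a side contributes more than $p/2$, then its earliest and latest straddling occurrences show that it is wide for the $a$-word of $\sigma$. By \eqref{Eq:wide} the total is at most $Np+p$. Now apply \eqref{Eq:bavard}.
\end{proof}

Erd\H os, Saks and S\'os \cite{ESS} proved that a connected graph of radius $r\ge1$ contains an induced path on $2r-1$ vertices. So the radius $r$ of any connected set of generators satisfies
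\begin{equation}\label{Eq:radius}
r\le d\qquad\text{and}\qquad 2r\le\Delta+2 .
\end{equation}

Take $U'=U$, let $a$ be a center of $U$, and let $\rho=\max(r-1,0)$, where $r$ is the radius of $U$. Then $P=1$. After replacing $c$ by $-c$ if necessary, we have $\mu_U(\tau_0)>0$, and so $M\ge p$. Proposition~\ref{Prop:main} gives
\[ \scl(c)\ \ge\ \frac1{4\rho+12}\ \ge\ \frac1{4d+8}. \]
This is the second inequality of Theorem~\ref{Thm:2}. If $U$ is complete, then $\rho=0$ and the first inequality follows too. Two cases remain.

\subsection*{When $U$ is neither complete nor a cycle}

The next lemma is familiar from Lov\'asz's proof of Brooks' coloring theorem \cite{Lov}.

\begin{lemma}
A connected graph that is neither complete nor a cycle has two distinct non-adjacent vertices $v,v'$ such that deleting either or both leaves a connected graph.
\end{lemma}

\begin{proof}
If there is a cut vertex, take non-cut vertices in two different end blocks. If the graph is $3$-connected, take any non-adjacent pair.

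Otherwise the graph is $2$-connected and has a separating pair. Some separating pair contains a vertex $x$ of degree at least $3$. Indeed, if there is a vertex of degree $2$, use the two vertices bounding a maximal path of such vertices. Deleting $x$ leaves a connected graph with a cut vertex. Each of its end blocks contains a non-cut vertex adjacent to $x$. Choose $v,v'$ in this way from two different end blocks. Deleting $x,v,v'$ leaves a connected graph, and $x$ has a third neighbor.
\end{proof}

Choose such $v,v'$ in $U$ and put $U'=U-\{v,v'\}$. Both $v$ and $v'$ have neighbors in $U'$. Let $a$ be a center of $U'$ and let $\rho$ be the radius of $U'$. We claim that
\[ M\ \ge\ p\max(2,P). \]

Fix an $a$-letter $o$ of $\sigma$. Pointed diagrams have no automorphisms, and $vv'$ is not an edge. So a pointed $U$-diagram extending $(\sigma,o)$ is determined by its pointed restrictions to $U-\{v\}$ and to $U-\{v'\}$. Using these restrictions to index rows and columns, arrange the values of $\mu_U$ on such diagrams in a matrix, with zeros elsewhere.

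Any word whose $U'$-diagram is $\sigma$ contains $v$ and $v'$, since they appear in the turns of their neighbors. Hence the row sums are values of $\mu_{U-\{v\}}$, and the column sums are values of $\mu_{U-\{v'\}}$. All of these vanish, by the minimality of $U$.

The diagram $\tau_0$ supplies $P$ equal non-zero entries. Since the sum of all entries is zero, the positive entries add up to at least $P$. They also add up to at least $2$, because a non-zero integer matrix with zero row and column sums has at least two positive entries. Summing over the $p$ choices of $o$ in a period of $\sigma$ proves the claim.

Proposition~\ref{Prop:main} and \eqref{Eq:radius} now give
\[ \scl(c)\ \ge\ \frac{\max(2,P)}{4(\rho+2P+1)}\ \ge\ \frac1{2\rho+10}\ \ge\ \frac1{\Delta+12}. \]

\subsection*{When $U$ is a cycle}

Let $U$ be the induced cycle $x_0,\dots,x_{m-1},x_m=x_0$, with $m\ge4$. Then $\Delta\ge m-2$. Among the diagrams with $\mu_U\ne0$, choose $\tau$ with the most $x_0$-letters per period. We may assume that $\mu_U(\tau)>0$. Let $T$ be the period of $\tau$, and say that it shifts the $x$-letters by $p_x$.

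For each $x\in U$ choose one $T$-orbit of $x$-letters, and call its members \emph{markers}. Markers of adjacent generators alternate. So we can label the markers of $x_i$ as $Z(i,j)$, for $0\le i\le m$ and $j\in\mathbf Z$, in such a way that
\[ Z(i,j)\ <\ Z(i+1,j)\ <\ Z(i,j+1)=TZ(i,j). \]
Then $Z(m,j)=Z(0,j+\omega)$ for a constant $\omega$. We have $0<\omega<m$, because $Z(m,j-m)<Z(0,j)<Z(m,j)$.

For $t\in\{0,\dots,m-1\}$ define the \emph{centers}
\[ z_{x_i}\ =\ Z\big(i,\lfloor(t-i\omega)/m\rfloor\big). \]
The definitions at $i=0$ and $i=m$ agree. Consider an edge $xy=x_ix_{i+1}$. Then
\begin{equation}\label{Eq:types}
\begin{aligned}
z_x<z_y<Tz_x&\quad\text{for $m-\omega$ values of $t$,}\\
T^{-1}z_x<z_y<z_x&\quad\text{for the other $\omega$ values.}
\end{aligned}
\end{equation}
Let $\Pi_t$ be the pattern whose $x$-run goes from $T^{-2}z_x$ to $T^2z_x$. Let $C(g)$ be the total number of occurrences of $\Pi_0,\dots,\Pi_{m-1}$ in $g$. As before, only diagrams with $\mu_U\neq0$ contribute to $\bar h(c)$, and Lemma~\ref{Lem:recognize} gives $\bar h(c)=m\,\mu_U(\tau)\ge m$.

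\begin{claim}
Let $O,O'$ be occurrences of $\Pi_t,\Pi_{t'}$ in the same word. If their $x$-centers are at most $2p_x$ apart for some $x$, then $O$ and $O'$ differ by a power of $T$. In particular their $y$-centers differ by a multiple of $p_y$ for every $y$.
\end{claim}

To prove this, number the $y$-letters consecutively. Both occurrences then act on $y$-letters by translations, say with $O(i)=O'(i+\delta_y)$. Suppose the images of the two $x$-runs share more than $p_x$ letters, as they do for the given $x$. Then the $x$-word of $\tau$ is invariant under the shift by $\delta_x$. For a neighbor $y$, the equation $F_{xy}(i+\delta_x)=F_{xy}(i)+\delta_y$ holds for $p_x$ consecutive values of $i$, and hence for all $i$. It follows that $\delta_y/p_y=\delta_x/p_x$.

If $t\le t'$, each center of $\Pi_{t'}$ is $0$ or $1$ periods later in $\tau$ than the corresponding center of $\Pi_t$. So the distance between the $y$-centers of $O$ and $O'$, measured in periods, differs by at most $1$ from the distance at the given generator. It is thus at most $3$, and the images of the $y$-runs share more than $p_y$ letters. Continuing around the cycle, we see that the shifts $\delta_y$ define an automorphism of $\tau$. This proves the claim.

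Now fix a tripod. By the claim, distinct occurrences of one $\Pi_t$ in one side have $x$-centers at least $p_x$ apart, for every $x$. By \eqref{Eq:types} they come in the same order at every $x$. So among those with all centers before the break, only the last two can straddle. Among those with all centers after the break, only the first two can. Over all sides and all $t$, this accounts for at most $12m$ straddling occurrences.

Every other straddling occurrence has centers both before and after the break. So it \emph{rises} at some edge $xy=x_ix_{i+1}$, meaning that its $x$-center is before the break and its $y$-center is after. It also \emph{falls} at some edge, meaning the opposite. Fix an edge $xy=x_ix_{i+1}$. If $O$ rises there, then the first line of \eqref{Eq:types} holds, and the break lies between $O(z_x)$ and $O(Tz_x)$. If $O$ falls there, then the second line holds, and the break lies between $O(T^{-1}z_x)$ and $O(z_x)$. We draw three conclusions.
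\begin{enumerate}
\item In either case the side is wide for the $x$-word of $\tau$. By \eqref{Eq:wide}, all rises and falls at this edge take place in one side.
\item For each $t$, at most one occurrence of $\Pi_t$ rises or falls at this edge. Indeed, two of them would have $x$-centers less than $p_x$ apart.
\item The edge cannot carry both a rise $O$ and a fall $O'$. Otherwise the $x$-center of $O'$ would follow that of $O$ by less than $2p_x$, and hence by exactly $p_x$. Both $y$-centers would lie between these two $x$-letters, where there are just $p_y$ $y$-letters. By the claim they would coincide. But one is after the break and the other is before it.
\end{enumerate}

Suppose that $\alpha$ edges carry rises. There are then at most $\alpha(m-\omega)$ rises and at most $(m-\alpha)\omega$ falls. The smaller of these numbers is at most their average with weights $\omega/m$ and $(m-\omega)/m$, which is $\omega(m-\omega)\le m^2/4$. So we may take $D=m^2/4+12m$ in \eqref{Eq:bavard}, and
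\[ \scl(c)\ \ge\ \frac1{m+48}\ \ge\ \frac1{\Delta+50}. \]
All cases of Theorem~\ref{Thm:2} are now proved. \qed

\section{The unique summit property}\label{Sec:summit}

We return to $G=A*B$ and the set $W$ of Section~3. The first lemma is a form of the classical cycle lemma for partial sums.

\begin{lemma}\label{Lem:cycle}
Fix a right order on $G$. Let $x_1,\dots,x_l$ be a cyclic sequence in $G$ such that no product of one or more cyclically consecutive terms, of any length, is trivial. Then either this sequence or $x_l^{-1},\dots,x_1^{-1}$ can be divided cyclically into blocks so that each block has product $<1$ and each non-empty proper initial part of a block has product $>1$. If $x_j\cdots x_l<1$ for all $j$, then the original sequence can be so divided, with a block ending at $x_l$.
\end{lemma}

\begin{proof}
For the last assertion, start at $x_1$ and end a block as soon as its product is $<1$. The hypothesis ensures that a block ends at $x_l$.

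In general, extend the sequence periodically. Put $v_{ij}=x_{i+1}\cdots x_j$ and $v_{ji}=v_{ij}^{-1}$ for $i<j$. Declare $i\prec j$ if $v_{ij}>1$. This is a total order on $\mathbf Z$, invariant under translation by $l$. Let $i$ be the least of $0,\dots,l-1$ in this order.

If $i\prec i-l$, then $i\prec j$ for all $i-l\le j<i$. So $v_{ji}<1$ for these $j$, and the last assertion applies to the rotation ending at $x_i$. Otherwise $i\prec i+l$, and $i\prec j$ for all $i<j\le i+l$. Then it applies to the rotation of the inverse sequence ending at $x_{i+1}^{-1}$.
\end{proof}

\begin{theorem}\label{Thm:summit}
The set $W$ has a cutting of multiplicity one.
\end{theorem}

\begin{proof}
First we show that cuttings exist. Choose letters $a\in A$ and $b\in B$ from one word of $W$. Let $A$ and $B$ act on $\R$ so that $0\cdot a>0>0\cdot b$. A refinement of the resulting action of $G$ has $a>1>b$. Apply Lemma~\ref{Lem:cycle} to the letters of each word. In either direction the chosen word has a letter $>1$, so some piece has at least two letters.

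Define the \emph{complexity} of a cutting to be its multiplicity plus its number of pieces. Among the cuttings of least complexity, choose one whose summit $g$ is longest as a word. Let $\ell$ be its multiplicity. We show that $\ell=1$. By symmetry we may assume that the last letter of $g$ lies in $A$.

\medskip\noindent\emph{Step 1: deforming the action.}
Realize the order by an action on the interval $(0,1)$ with base point $\beta$, and extend it to $\R$ by the identity. Put $q=\beta\cdot g$. Choose $q_0<q$ greater than the height of every prefix $p\ne g$ of a piece, including the empty prefix and the whole piece.

For $s\in[q,1]$, let $f_s$ be the homeomorphism of $\R$ that is the identity on $(-\infty,q_0]$, affine on $[q_0,q]$, and the translation by $s-q$ on $[q,\infty)$. Define a new action of $G$ by leaving the action of $A$ unchanged and letting $b\in B$ act by
\[ y\ \longmapsto\ f_s^{-1}\big(f_s(y)\cdot b\big). \]
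Heights vary continuously with $s$, and $s=q$ gives the original action.

A prefix that does not properly extend $g$ keeps its height, since each of its $B$-letters starts and ends below $q_0$. The height of any other prefix is at least its original height. This follows by induction on length, because $f_s(y)\ge y$, and the original height after a $B$-letter lies below $q_0$, where $f_s^{-1}$ is the identity.

For $s=q$, the proper prefixes that properly extend $g$ have height $<q$, and the pieces that begin with $g$ have height $<\beta$. For $s=1$ one of these inequalities fails: a prefix $gb$ has height $q$, because $f_1(q)=1$ is fixed by $b$. Take the least $s$ at which one of them fails. The resulting action has the following properties.
\begin{itemize}
\item[(i)] Each non-empty proper prefix $p$ of a piece satisfies $\beta<\beta\cdot p\le q$. Equality holds for $p=g$, and holds only if $p$ begins with $g$.
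\item[(ii)] Each piece $e$ satisfies $\beta\cdot e\le\beta$, with equality only if $e$ begins with $g$.
\end{itemize}
Call a piece \emph{closed} if equality holds in (ii). Call a proper prefix $p\ne g$ a \emph{tie} if it has height $q$. By the choice of $s$, there is a tie or a closed piece.

\medskip\noindent\emph{Step 2: regrouping.}
Consider any action satisfying (i) and (ii), and any refinement of it. Apply Lemma~\ref{Lem:cycle} to the sequence of pieces of each word, and use the blocks as new pieces.

If a word has a piece that is not closed, list that piece last. All terminal products then have height $<\beta$, so we can keep the direction of the word. In each of its blocks, all pieces but the last are closed. A word in which every piece is closed may be reversed; its pieces and their inverses all fix $\beta$.

In both cases, a prefix of a block that ends inside an old piece has the same height as the prefix of the old piece ending at that position. This height is greater than $\beta$. So we obtain a cutting, whose summit has height $q$.

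The number of pieces has not increased. Neither has the multiplicity, since a block can reach height $q$ only if it contains one of the $\ell$ old pieces that begin with $g$, or the inverse of one. By minimality of the complexity, we conclude:
\begin{equation}\label{Eq:regroup}
\text{every block is a single old piece or its inverse, and the multiplicity is still $\ell$.}
\end{equation}

\medskip\noindent\emph{Step 3: there are no ties.}
Suppose the action of Step~1 has a tie $p$. Let $E\in\{A,B\}$ be the factor that does not contain the first letter of $g$. Let $J$ be a small interval about $\beta$ that contains no height of a non-empty proper prefix. Let $\theta$ be an increasing homeomorphism supported in $J$, with $\theta(\beta)<\beta$. Change the action of each $x\in E$ to $y\mapsto\theta(\theta^{-1}(y)\cdot x)$.

For a piece beginning with $g$, the heights of its proper prefixes do not change. Its own height is unchanged if its last letter is not in $E$, and becomes less than $\beta$ if its last letter is in $E$. For all other pieces the inequalities in (i) and (ii) are strict, so they persist if $J$ is small enough. Thus (i) and (ii) still hold, and $p$ is still a tie.

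No word now consists entirely of closed pieces. Indeed, each piece of such a word would be followed by $g$, and so would end with a letter of $E$.

Choose a refinement with $p>g$. Step~2 reverses no word, so by \eqref{Eq:regroup} it gives a cutting with the same pieces and the same complexity. Its summit has height $q$ and is larger than $g$. By (i) the summit properly extends $g$. This contradicts the choice of $g$.

\medskip\noindent\emph{Step 4: conclusion.}
The action of Step~1 therefore has no ties, and has a closed piece $e_0$. Choose a refinement with $e_0>1$ and apply Step~2. By \eqref{Eq:regroup}, the word containing $e_0$ is reversed.

Each of the $\ell$ old pieces $e$ beginning with $g$ contributes exactly one prefix of height $q$ to the new cutting. This prefix is $g$ if the word containing $e$ is not reversed, and it represents $e^{-1}g$ if the word is reversed. There are no other prefixes of height $q$. As the multiplicity is still $\ell$, these $\ell$ prefixes are all equal, and so all equal $e_0^{-1}g$.

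Hence every piece beginning with $g$ spells $e_0$ and lies in a reversed word. All pieces of a reversed word are closed, and so begin with $g$. Thus each reversed word is a power of $e_0$. But no word of $W$ is a proper power, and no two agree up to rotation and inversion. So there is only one reversed word, and it is the single piece $e_0$. Therefore $\ell=1$.
\end{proof}

\end{document}
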